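\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Yb}{\overline{\mathcal{Y}}}
\newcommand{\gf}{\mathfrak{g}}
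\newcommand{\nf}{\mathfrak{n}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\zf}{\mathfrak{z}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\gt}{\widetilde{\mathfrak{g}}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}

\title{Singularities of Steinberg deformation rings for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split reductive group, let $l$ be a prime larger than its Coxeter number, and let $F$ be a local field whose residue field has order $q\equiv 1\bmod l$. We prove that the Steinberg component of the moduli space of $G$-valued Langlands parameters over $\Z_l$ is Cohen--Macaulay. Funck and Shotton proved this for $GL_2$ and $GL_3$. We also show that the special fibre is supported on the whole nilpotent commuting variety, that it is normal only when all simple factors have type $A_1$ or $A_2$, and that it is not reduced in type $C_6$. The proof is an induction over Levi subgroups, using Koszul complexes on the flag variety and traces of affine braids.
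\end{abstract}
\maketitle

\section{Introduction}

Fix a local field $F$ whose residue field has $q$ elements, and a prime $l\nmid q$. Let $\Oc$ be the ring of integers of a finite extension $E/\mathbb{Q}_l$, with uniformiser $\varpi$ and residue field $\F$, and let $G$ be a split connected reductive group over $\Oc$. Tame Langlands parameters with values in $G$ are parametrized by
\[\mathcal{M}=\{(\Phi,\Sigma)\in G\times G:\Phi\Sigma\Phi^{-1}=\Sigma^q\}.\]
This scheme is a flat complete intersection \cite{DHKM}. Its irreducible components, whose completed local rings occur in the Taylor--Wiles--Kisin method, are harder to control, because they are given only as Zariski closures.

We study the \emph{Steinberg component} $\Xc_{\St}$, the closure of the locus in $\mathcal{M}_E$ where $\Sigma$ is regular unipotent. For $G=GL_n$ with $n\le 3$, $l>n$ and $q\equiv1\bmod l$, Funck and Shotton \cite{FS} proved that $\Xc_{\St}$ is Cohen--Macaulay and that its special fibre is reduced and normal. Let $h$ be the largest Coxeter number of a simple factor of $G$, so that $h=n$ for $GL_n$. Our main result is the following.

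\begin{theorem}\label{thm:main}
Let $G$ be any split connected reductive group. If $l>h$ and $q\equiv1\bmod l$, then $\Xc_{\St}$ is Cohen--Macaulay.
\end{theorem}

The other two conclusions of \cite{FS} do not survive in this generality.

\begin{theorem}\label{thm:fibre}
Keep the hypotheses of Theorem~\ref{thm:main}, and suppose that $G$ has connected centre. Let $\overline{\Xc}_{\St}$ be the geometric special fibre.
\begin{enumerate}
\item The points of $\overline{\Xc}_{\St}$ are all the commuting pairs $(\Phi,\Sigma)$ with $\Sigma$ unipotent and $\Phi$ unipotent modulo the centre. Its irreducible components correspond to the distinguished nilpotent orbits.
\item It is irreducible if and only if every simple factor has type $A_n$, $B_2$ or $B_3$. In that case it is reduced, and $\Xc_{\St}$ is normal.
\item It is normal if and only if every simple factor has type $A_1$ or $A_2$.
\item It is not reduced if some simple factor has type $C_6$.
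\end{enumerate}
\end{theorem}

We expect Theorem~\ref{thm:main} to hold for all $q$ and $l$, but we do not prove this. The congruence on $q$ is needed to construct the action of a relative Weyl group in section~\ref{sec:weyl}. We also do not classify the groups for which the special fibre is reduced.

The case of $GL_2$ goes back to Shotton \cite{Sho}, and Funck \cite{Fun} showed that $\Xc_{\St}$ is smooth for general $G$ when the order of $q$ modulo $l$ is large. Ginzburg \cite{Gin} proved that the normalization of the commuting variety is Cohen--Macaulay in characteristic zero. Sempliner and Yang \cite{SY} recently proved that the commuting scheme itself is normal and Cohen--Macaulay in characteristic zero and, with two exceptions, in characteristic $l>h$. These results do not isolate the Steinberg component, and we do not use them.

Like \cite{FS}, which follows Snowden \cite{Sno}, we add a Borel subgroup to the parameter and study the resulting space $Y$. We treat $Y$ as a derived scheme. The problem is to show that $\Oc_Y$ and $\omega_Y$ have no higher cohomology. The weight of $\omega_Y$ is the sum of the simple roots, which is not dominant outside types $A$ and $B$. We therefore proceed indirectly, in three steps.

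First, Langlands' partition of the weight lattice expresses the cohomology of $\omega_Y$ in terms of complexes induced from proper Levi subgroups. This step was suggested by the categorical Langlands conjectures \cite{Zhu} together with the non-temperedness of the constant sheaf on $\mathrm{Bun}_G$ \cite{AG,Ber}; neither is used in the proof. Second, the most basic of the induced complexes are traces of positive affine braids, and these are controlled by the noncommutative Springer resolution \cite{BM}. That way of bounding traces is due to Propp \cite{Pro}. For $GL_n$, the relation between braid traces and complexes like ours is the subject of \cite{GN}, and traces of length zero elements are studied in \cite{BLM}. Third, the remaining complexes are split off from the basic ones by a relative Weyl group.

Section~\ref{sec:res} defines $Y$ and reduces Theorem~\ref{thm:main} to a statement about its cohomology. Sections~\ref{sec:koszul} and~\ref{sec:traces} introduce the complexes and the traces, and section~\ref{sec:induction} carries out the induction. Theorem~\ref{thm:fibre} is proved in section~\ref{sec:fibre}.

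\section{Resolution of the Steinberg component}\label{sec:res}

\begin{assumption}
Throughout, $l>h$ and $q\equiv1\bmod l$.
\end{assumption}

We may enlarge $\Oc$, and so take $\F$ to be algebraically closed. A bar denotes derived reduction modulo $\varpi$. Except in section~\ref{sec:deduce}, $G$ is adjoint, with simply connected cover $\Gt$ and Weyl group $W$. The orders of $W$ and $Z(\Gt)$ are prime to $l$. ``Equivariant'' refers to $\Gt$, and ``weight'' means weight of $\Gt$.

\subsection{The resolution}

Fix a Borel subgroup $B=TU$, and let $\nf$ be the Lie algebra of $U$. Choose the simple roots $S$ so that the weights of $\nf$ are negative. For $J\subset S$ put $\alpha_J=\sum_{\alpha\in J}\alpha$, and let $\nf_J\subset\nf$ be the sum of the root spaces other than $\gf_{-\alpha}$, $\alpha\in J$. Let $s\in T(\Oc)$ act by $q$ on $\gf_{-\alpha}$ for all $\alpha\in S$, and put
\[\delta(\Phi,x)=\Ad(\Phi)x-qx.\]
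On $sU\times\nf$ this map takes values in $\nf_S=[\nf,\nf]$. It is thus a section of a vector bundle on $G\times^B(sU\times\nf)$. Let $Y$ be its derived zero locus, so that $\Oc_Y$ is a Koszul complex. Let $f:Y\to G\times\gf$ be the natural proper map. Let $X$ be the closure of $f(Y_E)$, and let $X^{\reg}$ be the part of $X$ where $x$ is regular.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item $Y_E$ is a smooth irreducible variety, isomorphic to $X_E$.
\item $X^{\reg}$ is smooth over $\Oc$, its fibres are irreducible, and $f$ is an isomorphism over it. An automorphism of an equivariant line bundle on $X^{\reg}$ is a scalar in $\Oc^\times$.
\item The \'etale cover $\Gt\times\gf\to G\times\gf$ splits over $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $E$, the set $sU$ is one $U$-conjugacy class, $s$ has centralizer $T$, and $\Ad(s)-q$ is invertible on $\nf_S$. So $Y_E=G\times^T\bigoplus_{\alpha\in S}\gf_{-\alpha}$, which gives (1).

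Let $e$ be a sum of generators of the $\gf_{-\alpha}$, $\alpha\in S$. The orbit map $U\to e+\nf_S$ is smooth and surjective, and the centralizer $G_e$ is an affine space. Hence the regular part of $Y$ is $G\times^{G_e}sG_e$, and it embeds in $G\times\gf$. Its generic fibre is a single orbit. This gives (2).

For (3), lift $s$ to $\Gt$ using the square root of $q$ that is congruent to $1$. This lifts $f$. The translates of the image by $Z(\Gt)$ are disjoint, because the eigenvalues of $\Phi$ are congruent to $1$.
\end{proof}

\begin{theorem}\label{thm:res}
The complex $Rf_*\Oc_Y$ is isomorphic to $\Oc_X$. The scheme $X$ is Cohen--Macaulay, with dualizing sheaf $Rf_*\Oc_Y(\alpha_S)$.
\end{theorem}

This is proved at the end of section~\ref{sec:induction}.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:deduce}

Let $G$ be reductive, and let $X$ be the scheme attached to its adjoint group. The centre $Z(G)$ is smooth, so it suffices to show that
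\begin{equation}\label{eq:product}
\Xc_{\St}\cong Z(G)\times X.
\end{equation}
As $l>h$, there is a $B$-equivariant exponential isomorphism $\nf\to U$ over $\Oc$ \cite[\S5]{Sei}. On each geometric fibre it extends to an isomorphism from the nilpotent cone to the unipotent variety, since both are normal. Lift $\Phi$ to $\Gt$ as in Lemma~\ref{lem:basic}(3). Then $(z,\Phi,x)\mapsto(z\Phi,\exp x)$ is a proper map $Z(G)\times Y\to G\times G$. By Theorem~\ref{thm:res} it factors through a finite map on $Z(G)\times X$.

The map $Z(G)\times\Gt\to G$ is finite \'etale with kernel isomorphic to $Z(\Gt)$, and the translates of $X$ by $Z(\Gt)$ are disjoint. So our finite map is a closed immersion on each geometric fibre, and hence a closed immersion. Its image is flat and reduced. The parameters with $\Sigma$ regular unipotent form a dense subset of its generic fibre. This proves \eqref{eq:product}. \qed

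\section{Koszul complexes on the flag variety}\label{sec:koszul}

\subsection{Four complexes}

For $J\subset S$, let $L_J$ be the standard Levi subgroup, $Z_J$ its centre (a torus), and $\zf_J$ the Lie algebra of $Z_J$. For a standard Levi subgroup $L$, let $\Cc_L$ be the derived zero locus of $\delta:L\times\mathfrak{l}\to\mathfrak{l}$. Let $D(L)$ be the stable $\infty$-category of quasi-coherent complexes on $\Cc_L$ that are equivariant for the preimage of $L$ in $\Gt$. A complex is \emph{connective} if it has no cohomology in positive degrees, and a \emph{sheaf} if it has cohomology only in degree zero.

For $L\subset L'$ we have a functor $\Ind:D(L)\to D(L')$. It pulls back to the analogous quotient stack for the standard parabolic subgroup, and then pushes forward. By base change these functors are coherently transitive; see \cite{GR} for the formalism.

Let $\mu$ be a weight. Each row of the following table specifies a $B$-variety $V$ and a $B$-module in which $\delta$ takes its values. The complex named in that row is the direct image in $D(G)$ of the line bundle $\Oc(\mu)$ on the derived zero locus of $\delta$ in $G\times^BV$.
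\[
\begin{array}{c|c|c|l}
 & V & \text{target of }\delta & \\ \hline
\Yc(J,\mu) & sU\times\nf & \nf_J & \\
\Zc(J,\mu) & sZ_JU\times\nf & \nf_J & \\
\Rc(J,\mu) & Z_JU\times(\zf_J\oplus\nf) & \nf_J & \text{(over $\F$ only)}\\
\Tc(J,\mu) & sZ_JU\times(\zf_J\oplus\nf) & \zf_J\oplus\nf_J &
\end{array}
\]
Thus $\Yc(S,\mu)=Rf_*\Oc_Y(\mu)$. If $L\supset L_J$, the same definitions give complexes in $D(L)$, which we mark with a subscript $L$. By base change they induce to the complexes for $G$. They are obtained from the complexes for the adjoint group of $L$ by pulling back and, where necessary, fixing the central components of $\Phi$ and $x$. They are also compatible with products of groups. We use these reductions freely.

\begin{lemma}\label{lem:formal}
\begin{enumerate}
\item For $\alpha\notin J$ there is an exact triangle
\[\Yc(J\cup\{\alpha\},\mu+\alpha)[1]\to\Yc(J,\mu)\to\Yc(J\cup\{\alpha\},\mu).\]
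\item We have $\Yc(J,\mu)=\Zc(J,\mu)\otimes^L_{\Oc[Z_J]}\Oc$ and $\overline{\Zc}(J,\mu)=\Rc(J,\mu)\otimes^L_{\F[\zf_J]}\F$.
\item If $\Tc=\Tc(J,\mu)$ is connective, then so are the other three complexes. Moreover $H^0\Rc=H^0\Tc\otimes\F$ and $H^0\Zc=H^0\Tc\otimes_{\Oc[\zf_J]}\Oc$.
\end{enumerate}
\end{lemma}

\begin{proof}
The line $(\nf_J/\nf_{J\cup\{\alpha\}})^*\subset\nf_J^*$ has weight $\alpha$ and is killed by the Koszul differential. This gives (1), and (2) is clear. The $\zf_J$-component of $\delta$ vanishes modulo $\varpi$. So $\overline{\Tc}$ has a finite filtration with top quotient $\Rc$, whose other graded pieces are copies of $\Rc[i]$ with $i\ge1$. Hence $\overline{\Tc}$ and $\Rc$ have the same top cohomology. The same argument compares $\Tc\otimes^L_{\Oc[\zf_J]}\Oc$ with $\Zc$.
\end{proof}

\begin{lemma}\label{lem:CM}
Put $d=\dim G$ for $\Zc(J,\mu)$, and $d=\dim G+\dim Z_J$ for $\Rc(J,\mu)$. Up to a shift by $d$, the Grothendieck dual of either complex is obtained by replacing $\mu$ with $\alpha_J-\mu$. If the complex and its dual are both connective, then it is a Cohen--Macaulay sheaf of pure (relative) dimension $d$. In the case of $\Zc(J,\mu)$ it is then flat over $\Oc$. In particular this applies to $\Yc(S,\mu)=\Zc(S,\mu)$.
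\end{lemma}

\begin{proof}
The zero locus has virtual dimension $d$. By adjunction its dualizing line bundle has weight $-2\rho+4\rho-(2\rho-\alpha_J)=\alpha_J$.

Over a field, the pairs with $\delta=0$ and $x$ in a given adjoint orbit form a variety of dimension at most $\dim G$. There are finitely many nilpotent orbits, and for $\Rc$ the semisimple part of $x$ is conjugate into $\zf_J$. So on each fibre the support has dimension at most $d$. The normalized dual of a connective complex with such a support lies in degrees $\ge0$. So both complexes are sheaves, and a sheaf whose dual is a sheaf is Cohen--Macaulay. A coherent complex whose derived reduction and generic fibre are sheaves is a flat sheaf.
\end{proof}

\subsection{Newton points}

We give vectors coordinates in the basis $S$, order them coordinatewise, and let $\hgt$ be the sum of the coordinates. Call a pair $(I,\mu)$, with $I\subset S$ and $\mu$ a weight, \emph{superbasic of slope $\nu$} if
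\[\mu=\nu+\sum_{\alpha\in I}f_\alpha\alpha,\qquad \nu\perp I,\qquad 0<f_\alpha<1.\]
Then $(I,\alpha_I-\mu)$ is superbasic of slope $-\nu$. The vector $\sum f_\alpha\alpha$ is a weight for the root system $I$ with no integral coordinate. By the tables of minuscule weights, each component of $I$ has type $A_{m-1}$ for some $m$. Number the roots of such a component along the chain. Then $2f_i-f_{i-1}-f_{i+1}\in\Z$, so
\begin{equation}\label{eq:coprime}
f_i\equiv if_1\bmod\Z,\quad\text{and $f_1$ has order $m$ in $\mathbb{Q}/\Z$.}
\end{equation}

Fix a coset $\Lambda$ of the root lattice in the weight lattice. For a real vector $\nu$, let $\fl{\nu}$ be the largest element of $\Lambda$ that is $\le\nu$, and let $\ce{\nu}$ be the smallest that is $\ge\nu$. Define $I(\nu)$ by $\ce{\nu}-\fl{\nu}=\alpha_{I(\nu)}$, and let $J(\nu)$ be the set of simple roots orthogonal to $\nu$. We call $\nu$ a \emph{Newton point} if it is dominant and $I(\nu)\subset J(\nu)$. In that case $(I(\nu),\ce{\nu})$ is superbasic of slope $\nu$. The origin is always a Newton point.

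By Langlands' lemma \cite[\S IV.6]{BW}, each $v$ lies in $\nu-\sum_{\alpha\in J(\nu)}\mathbb{R}_{\ge0}\alpha$ for a unique dominant $\nu$, and $\nu$ is an increasing function of $v$. This gives a partition
\begin{equation}\label{eq:partition}
\Lambda=\coprod_{\nu\text{ Newton}}\Omega_\nu,\qquad\Omega_\nu=\fl{\nu}-\N^{J(\nu)}.
\end{equation}
There are finitely many Newton points of bounded height. If we list them by increasing height, then every initial union of the $\Omega_\nu$ is closed downwards.

\section{Traces of affine braids}\label{sec:traces}

\subsection{The braid group action}

Let $\gt=G\times^B\mathfrak{b}$, with its maps $x:\gt\to\gf$ and $a:\gt\to\tf$. Let $W_{\aff}$ be the semidirect product of $W$ with the weight lattice, and let $\BB$ be its braid group. The group $\BB$ contains lifts $T_w$ of the elements of $W_{\aff}$. It is generated by the $T_\alpha=T_{s_\alpha}$, $\alpha\in S$, and a lattice of elements $\theta_\lambda$. These satisfy
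\begin{equation}\label{eq:bernstein}
T_\alpha^{-1}=\theta_{-\lambda}T_\alpha\theta_{\lambda-\alpha}\quad\text{if }\langle\lambda,\alpha^\vee\rangle=1.
\end{equation}
Let $\BB^0$ be the subgroup lying over the non-extended affine Weyl group. We need two results from the literature.

\begin{theorem}[{\cite[\S\S1.3--1.5]{BR}}]
There are $\Gt\times\Gm$-equivariant kernels $\Kc_b$ on $\gt\times\gt$ over $\Oc$, for $b\in\BB$, with $\Kc_b*\Kc_{b'}\cong\Kc_{bb'}$ and $\Kc_{\theta_\lambda}=\Oc_\Delta(\lambda)$. Up to a grading shift, $\Kc_{T_\alpha}$ is the structure sheaf of the smooth scheme $D_\alpha\subset\gt\times_\gf\gt$, the closure of the graph of $s_\alpha$ on the regular locus.
\end{theorem}

\begin{theorem}[{\cite[\S\S1.5--1.6]{BM}}]\label{thm:BM}
Over an algebraically closed field of characteristic $0$ or $>h$, there is a $\Gt\times\Gm$-equivariant tilting generator $\Ec$ on $\gt$ with the following property. Every $T_w$, $w\in W_{\aff}$, is right exact for the $t$-structure defined by $\RHom(\Ec,-)$. In particular, elements of length zero are exact.
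\end{theorem}

(Under the comparison with modular representations in \cite{BM}, the elements of length zero act by translation functors within an alcove \cite[\S2.1]{BMR}.)

For $\Phi\in G$ let $\gamma_\Phi$ be the automorphism $q^{-1}\Phi$ of $\gt$. Define $\Tr(b)$ by pulling $\Kc_b$ back along $(\Phi,m)\mapsto(m,\gamma_\Phi m)$ and pushing forward along $(\Phi,m)\mapsto(\Phi,x(m))$. It is an equivariant coherent complex on $G\times\gf$, with an action of $\Oc[\tf]$ through $a(m)$. For a word in the $\theta_\lambda$ and $T_\alpha$, it is the direct image of a line bundle on an iterated derived fibre product of the $D_\alpha$. This fibre product maps to $\Cc_G$, so the trace is an object of $D(G)$. For example, $\Tr(\theta_\mu)=\Tc(\emptyset,\mu)$.

\begin{lemma}\label{lem:trace}
\begin{enumerate}
\item The trace of a word involving only $T_\alpha$ with $\alpha\in J$ is induced from the corresponding trace for $L_J$. The latter is pulled back from the adjoint group of $L_J$.
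\item There is an isomorphism $\Tr(b_1b_2)\cong\Tr(b_2b_1)$ after pullback to $\Gt\times\gf$, and without pullback if $b_1\in\BB^0$. On cohomology it is linear over the functions on $G\times\gf$. It is semilinear over $\Oc[\tf]$ through the image of $b_1$ in $W$.
\item The dual of $\Tr(\theta_\lambda T_{\alpha_1}\cdots T_{\alpha_k})$, normalized by $\dim G$, is $\Tr(\theta_{-\lambda}T_{\alpha_1}^{-1}\cdots T_{\alpha_k}^{-1})$.
\item $\Tr(T_w)$ is connective for every $w\in W_{\aff}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $P$ be the parabolic subgroup with Levi factor $L=L_J$. The stack $\mathfrak{b}/B$ is the base change of its analogue for $L$ along the smooth map $\mathfrak{p}/P\to\mathfrak{l}/L$. The same holds for $D_\alpha/G$ when $\alpha\in J$. Now apply base change.

(2) The two sides are the cohomology on $G\times\gt\times\gt$ of
\[\Kc_{b_1}(m,m')\otimes\Kc_{b_2}(m',\gamma_\Phi m)\quad\text{and}\quad\Kc_{b_2}(m',m'')\otimes\Kc_{b_1}(m'',\gamma_\Phi m').\]
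Substitute $m''=\gamma_\Phi m$ and use the equivariance of $\Kc_{b_1}$. That kernel is equivariant for $G$ itself when $b_1\in\BB^0$. The linearity statements hold because $x(m)$ and $x(m')$ act equally on $\Kc_{b_1}$, while $a(m)$ and $a(m')$ differ by the image of $b_1$ in $W$.

(3) The canonical bundle of $\gt$ is trivial. So the kernel of $T_\alpha^{-1}$ is $\omega_{D_\alpha}$, and the dualizing line bundle of the fibre product is the tensor product of these.

(4) It suffices to work on a geometric fibre and to pull back to $\Gt$. Put $A=\End(\Ec)$. The bar construction resolves the diagonal, and hence the graph of $\gamma_\Phi$, by sums of copies of $\Ec^\vee\boxtimes\Ec$. So $\Tr(T_w)$ is the Hochschild homology of $A$ with coefficients in $\Oc_{\Gt}\otimes\RHom(\Ec,T_w\Ec)$, with one of the two actions twisted by $\gamma_\Phi$. This bimodule is connective by Theorem~\ref{thm:BM}.
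\end{proof}

\subsection{Superbasic braids}

Let $(I,\mu)$ be superbasic of slope $\nu$. List $I=\{\alpha_1,\dots,\alpha_k\}$ one component at a time, in order along each chain. Put
\[\beta(I,\mu)=\theta_{\mu-\alpha_I}T_{\alpha_1}\cdots T_{\alpha_k},\qquad\beta'(I,\mu)=\theta_\mu T_{\alpha_1}^{-1}\cdots T_{\alpha_k}^{-1}.\]
These two braids are conjugate. Indeed, choose $\lambda$ with $\langle\lambda-\alpha_1-\dots-\alpha_{i-1},\alpha_i^\vee\rangle=1$ for all $i$, and apply \eqref{eq:bernstein} to each factor. So, by Lemma~\ref{lem:trace}, the dual of $\Tr\beta(I,\mu)$ is $\Tr\beta(I,\alpha_I-\mu)$ after pullback to $\Gt\times\gf$.

\begin{proposition}\label{prop:positive}
\begin{enumerate}
\item If $\nu$ is dominant, then $\beta(I,\mu)$ is conjugate to some $T_w$, and so its trace is connective. If $\nu=0$, then $w$ has length zero.
\item If $\nu=0$ and $|S\setminus I|=1$, then $\beta(I,\mu)$ commutes with an element of $\BB^0$ whose image in $W$ acts on $\zf_I$ by $-1$.
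\end{enumerate}
\end{proposition}

\begin{proof}
We use alcove walks; see \cite{Gor}. Let $A_0$ be the fundamental alcove and let $y\in W_{\aff}$. Follow a gallery from $A_0$ to $yA_0$. Record an affine generator at each wall crossed in the dominant direction, and its inverse at each other wall. Finish with the length zero part of $y$. By the braid relations, the product $b_y\in\BB$ is independent of the gallery. It has three properties:
\begin{itemize}
\item $b_{t_\lambda y}=\theta_\lambda b_y$;
\item $b_{s_\alpha y}=T_\alpha^{-1}b_y$ if $yA_0$ lies in the strip $0<\alpha^\vee<1$, since a gallery inside the strip crosses only walls whose orientation $s_\alpha$ preserves;
\item $b_{yw}=b_yT_w$ if a minimal gallery from $yA_0$ to $ywA_0$ crosses all its walls in the dominant direction.
\end{itemize}

Write $s_i=s_{\alpha_i}$ and $u=t_\mu s_1\cdots s_k$. Choose a real vector $p$ with
\[\langle s_{i+1}\cdots s_kp,\alpha_i^\vee\rangle=f_{\alpha_i}\quad\text{for all }i.\]
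Then $p-s_1\cdots s_kp=\mu-\nu$, so $up=p+\nu$. On a component of type $A_{m-1}$ these conditions read $p_i-p_m=f_i$ in the usual coordinates. By \eqref{eq:coprime}, $p$ lies on no wall of a root of $L_I$. We are free to move $p$ along $I^\perp$, so we may assume that it lies in an alcove $yA_0$, with $y$ in the non-extended affine Weyl group.

The first two properties give $b_{uy}=\beta'(I,\mu)b_y$. Since $\nu$ is dominant, the third gives $b_{uy}=b_yT_{y^{-1}uy}$. If $\nu=0$, then $u$ preserves $yA_0$. This proves (1).

In (2), the possible $p$ form a line, namely the fixed locus of $u$. Take $p\in yA_0$ and $p'\in y'A_0$ close to, and on opposite sides of, a point $p_0$ where this line meets a wall. The elements $y^{-1}uy$ and $y'^{-1}uy'$ have length zero and lie in the same class modulo the non-extended group. They are therefore equal, and $b_{y'}b_y^{-1}$ commutes with $\beta'(I,\mu)$. Its image $y'y^{-1}$ fixes $p_0$, preserves the line, and moves one side of $p_0$ to the other.
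\end{proof}

\section{The vanishing theorem}\label{sec:induction}

\begin{theorem}\label{thm:induction}
Let $\Lambda$ be a coset of the root lattice. Put $I=I(0)$, $\mu=\ce{0}$, $r=|S\setminus I|$ and $\mu^+=\mu+\alpha_{S\setminus I}=\fl{0}+\alpha_S$.
\begin{enumerate}
\item $\Yc(S,\mu)$ and $\Yc(S,\mu^+)$ are flat Cohen--Macaulay sheaves.
\item If $I=S$, then $\Tr\beta(S,\mu)\cong\Yc(S,\mu)$.
\item $\Yb(S,\mu^+)[r]$ is a direct summand of $\Yb(I,\mu)$.
\end{enumerate}
\end{theorem}

Note that $\lambda\mapsto\alpha_S-\lambda$ sends $\mu$ and $\mu^+$ to the weights $\mu^+$ and $\mu$, respectively, of the coset $-\Lambda$. We prove the theorem, together with Proposition~\ref{prop:split} below, by induction on the rank, for all cosets at once. Assume both for groups of smaller rank. By part (2), Lemma~\ref{lem:trace}(1) and Proposition~\ref{prop:positive}, we then know the following.

\begin{lemma}\label{lem:levi}
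If $(J,\lambda)$ is superbasic and $J\ne S$, then $\Tr\beta(J,\lambda)\cong\Tc(J,\lambda)$. If in addition the slope is dominant, then all four complexes attached to $(J,\lambda)$ are connective.\qed
\end{lemma}

This isomorphism respects the action of $\Oc[\tf]$, at any place in the word. That action factors through $\Oc[\zf_J]$, because $1-qc$ is invertible on the complement of $\zf_J$ for a Coxeter element $c$ of $L_J$.

\subsection{The Newton filtration}

\begin{proposition}\label{prop:newton}
The complex $\Yc(S,\mu^+)$ is connective. Suppose that $G$ is simple, and let $S'$ be the set of $\alpha\in S$ for which $(S\setminus\{\alpha\},\mu^+)$ is superbasic of dominant slope. Then the natural map
\[\bigoplus_{\alpha\in S'}H^0\Zc(S\setminus\{\alpha\},\mu^+)\to H^0\Yc(S,\mu^+)\]
is surjective.
\end{proposition}

\begin{proof}
We may assume that $G$ is simple. Over $E$, every $\Yc(S,\lambda)$ is a line bundle on $X_E$, and each summand above surjects by Lemma~\ref{lem:formal}. So it suffices to work modulo $\varpi$.

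Let $N_\lambda$ be a \v{C}ech complex computing $\Yb(\emptyset,\lambda)$. Multiplication by the lines $\Oc(\alpha)\subset\nf^*$ gives anticommuting square-zero maps $\epsilon_\alpha:N_{\lambda+\alpha}[1]\to N_\lambda$. The Koszul complex of $\nf$ is locally free over the exterior algebra on the lines with $\alpha\in J$, and the quotient is the Koszul complex of $\nf_J$. Therefore
\[\Yb(J,\lambda)\simeq\bigoplus_{\kappa\in\N^J}N_{\lambda+\kappa}[2\hgt\kappa],\quad\text{with differential }d+\sum_{\alpha\in J}\epsilon_\alpha.\]
Put $v_0=\fl{0}$. Using these models, define for $v\in\Lambda$
\[M(v)=\Yb(S,v+\alpha_S)[2\hgt(v-v_0)].\]
Discarding summands gives strictly commuting surjections $M(v)\to M(v+\alpha)$. The intersection of their kernels over $\alpha\notin J$ is $\Yb(J,v+\alpha_S)[2\hgt(v-v_0)]$.

Let $C(\Lambda)$ be the cellular chain complex of the cubical decomposition of space with vertex set $\Lambda$, with coefficients in $M$. Thus the cube $[v-\alpha_K,v]$ contributes $M(v-\alpha_K)[|K|]$. This complex computes the homotopy colimit of $M$. It is acyclic, because $M(v)$ lies in degrees at most $\dim G/B-2\hgt(v-v_0)$.

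Group the cubes according to their top vertex $v$, using \eqref{eq:partition}. This gives an exhaustive increasing filtration of $C(\Lambda)$ with graded pieces $C(\Omega_\nu)$. Put $J=J(\nu)$. In each direction $\alpha\in J$ the cubes fill a half-line, which contracts to its upper endpoint. So $C(\Omega_\nu)$ is the total cofibre of the cube $(M(\fl{\nu}-\alpha_K))_{K\subset S\setminus J}$. That is,
\[C(\Omega_\nu)\simeq\Yb(J,\fl{\nu}+\alpha_J)\bigl[2\hgt(\fl{\nu}-v_0)-|S\setminus J|\bigr].\]
The first piece is $C(\Omega_0)\simeq\Yb(S,\mu^+)$.

Let $\nu\ne0$. Apply Theorem~\ref{thm:induction}(3) to $L_J$ and induce to $G$. This shows that $\Yb(J,\fl{\nu}+\alpha_J)[|J\setminus I(\nu)|]$ is a summand of $\Yb(I(\nu),\ce{\nu})$, which is connective by Lemma~\ref{lem:levi}. As $G$ is simple, all coordinates of $\nu$ are positive. Outside $I(\nu)$ they equal those of $\fl{\nu}$, so
\[\hgt(\fl{\nu}-v_0)\ge|S\setminus I(\nu)|.\]
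Hence $C(\Omega_\nu)$ lies in degrees at most
\[|S\setminus I(\nu)|-2\hgt(\fl{\nu}-v_0)\le-|S\setminus I(\nu)|\le-1.\]
Since $C(\Lambda)$ is acyclic, $\Yb(S,\mu^+)[1]$ lies in degrees $\le-1$. This is the first claim.

The bound $-1$ is attained only if $I(\nu)=J=S\setminus\{\alpha\}$ and $\fl{\nu}=v_0+\alpha$, that is, for the slopes attached to $\alpha\in S'$. The union of $\Omega_0$ with these $\Omega_\nu$ is closed downwards. The corresponding subcomplex is the cone of
\[\bigoplus_{\alpha\in S'}\Yb(S\setminus\{\alpha\},\mu^+)\to\Yb(S,\mu^+).\]
All other pieces lie in degrees $\le-2$, so this cone lies in degrees $\le-1$. The second claim follows, using Lemma~\ref{lem:formal}(2).
\end{proof}

\subsection{The case $I=S$}

Here $\mu=\mu^+$. So Theorem~\ref{thm:induction}(1) follows from Proposition~\ref{prop:newton} and Lemma~\ref{lem:CM}, and (3) is trivial. For (2) we may take $G=PGL_m$. Put
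\[\Fc=\Tr\beta(S,\mu),\qquad\Fc'=\Tr\beta(S,\alpha_S-\mu).\]
These complexes are connective, and they are dual after pullback to $\Gt\times\gf$. On their support we have $a=qca$ for a Coxeter element $c$. This forces $a=0$, so $x$ is nilpotent. As in Lemma~\ref{lem:CM}, both are flat Cohen--Macaulay sheaves of relative dimension $\dim G$. Over the regular locus each $D_\alpha$ is a graph, so there both restrict to line bundles on $X^{\reg}$.

\begin{lemma}
The only associated point of $\Fc$, or of $\Fc'$, is the generic point of $X$.
\end{lemma}

\begin{proof}
By flatness we may work over $\overline{E}$. Pull back to $\Gt=SL_m$. By Proposition~\ref{prop:positive}, $\Fc\cong\Tr(\tau)$ for a length zero element $\tau$, and $\tau^m=1$. The centre of $\Gt$ acts on $\Fc$ by a faithful character, by \eqref{eq:coprime}.

Since $\tau$ is exact, we may replace $\Ec$ by $\bigoplus_{i<m}\tau^i\Ec$. Then $\tau$ induces a graded automorphism of $A=\End(\Ec)$ that commutes with $\Gt$. By the proof of Lemma~\ref{lem:trace}(4), $\Fc$ is the quotient of $\Oc_{\Gt}\otimes A$ by commutators twisted by $\gamma_\Phi\tau$ (up to inverting either factor). Commutators with $1$ show that $\gamma_\Phi$ acts on the fibre of $\Fc$ at $(\Phi,x)$ as $\tau^{\pm1}$ does. All these fibres are quotients of one finite-dimensional $\tau$-stable subspace of $A$. So the eigenvalues of $\gamma_\Phi$ on them lie in a fixed finite set.

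The support of $\Fc$ is a union of irreducible components of $\{\delta=0,\ x\text{ nilpotent}\}$. Suppose that one of them lies over a non-regular orbit, with Jordan blocks $m_i$. Let $H$ be the connected centre of a Levi subgroup in which such an $x$ is regular. The component contains $\Phi_0H\times\{x\}$ for some $\Phi_0$ commuting with $H$. This subvariety is fixed pointwise by the diagonalizable group generated by $\gamma_{\Phi_0}$, $H$ and $Z(\Gt)$.

Let $\chi$ be a weight of this group that occurs in $\Fc$ at the generic point of the subvariety. Then $\chi(\gamma_{\Phi_0}t)$ takes finitely many values as $t$ varies in $H$, so $\chi$ is trivial on $H$. But $H\cap Z(\Gt)$ has order $m/\gcd(m_i)>1$, and $\chi$ is faithful on $Z(\Gt)$. This is a contradiction. The same argument applies to $\Fc'$.
\end{proof}

By Lemma~\ref{lem:basic}(3), $\Fc$ and $\Fc'$ are therefore dual without pullback. Also, $\Fc$ and $\Yc(S,\mu)$ embed in their modules of sections over $X^{\reg}$.

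Let $\alpha\in S'$ and $J=S\setminus\{\alpha\}$. The divisor $\{\alpha(a)=0\}$ of the diagonal is contained in $D_\alpha$. Restricting the kernel of $T_\alpha$ to this divisor and using Lemma~\ref{lem:levi}, we obtain
\[\Fc'\to\Tc(J,\alpha_J-\mu)\otimes^L_{\Oc[\zf_J]}\Oc\to\Zc(J,\alpha_J-\mu).\]
Over the regular locus this composite is a surjection of line bundles on $X^{\reg}$, hence an isomorphism. Its dual is a map $\Zc(J,\mu)\to\Fc$ that is an isomorphism over $X^{\reg}$.

Thus $\Fc$ and $\Yc(S,\mu)$ are isomorphic over $X^{\reg}$, and by Lemma~\ref{lem:basic}(2) the isomorphism is unique up to a scalar. Under it, $\Fc$ contains the image of $H^0\Zc(J,\mu)$ for every $\alpha\in S'$. By Proposition~\ref{prop:newton}, $\Yc(S,\mu)\subset\Fc$. Likewise $\Yc(S,\alpha_S-\mu)\subset\Fc'$, and dualizing gives $\Fc\subset\Yc(S,\mu)$. The composite of the two inclusions is a unit, by Lemma~\ref{lem:basic}(2). This proves Theorem~\ref{thm:induction}(2).

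\subsection{The relative Weyl group}\label{sec:weyl}

From now on $r\ge1$. Write $Z=Z_I$ and $\zf=\zf_I$. For $K\subset S\setminus I$ put
\[L^K=L_{I\cup K},\qquad R_K=\Rc_{L^K}(I,\mu),\qquad R=R_{S\setminus I}.\]
Then $\Ind R_K=R_{K'}$ for $K\subset K'$. The pairs $(I,\mu)$ and $(I,\alpha_I-\mu)$ both have slope zero. By Lemmas~\ref{lem:levi} and~\ref{lem:CM}, the $R_K$ and $\Zc(I,\mu)$ are Cohen--Macaulay sheaves. Since $R\otimes^L_{\F[\zf]}\F=\overline{\Zc}(I,\mu)$ is a sheaf, the graded module $R$ is flat over $\F[\zf]$.

Let $\zf^\circ\subset\zf$ be the set of elements whose centralizer is $L_I$. Let $X_I$ be the scheme $X$ for the adjoint group of $L_I$, and put
\[\Uc=G\times^{L_I}\bigl(Z\times\zf^\circ\times\overline{X}{}_I^{\reg}\bigr).\]
This smooth irreducible variety is open in the support of $R$ on $G\times\gf\times\zf$, and $R$ is a line bundle on it. Its complement has smaller dimension, by the count in Lemma~\ref{lem:CM}. Here we use that $L_I$ has type $A$, so that a non-regular nilpotent element is centralized by a non-central torus. Hence $R$ embeds in its sections over $\Uc$.

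\begin{lemma}\label{lem:units}
Let $\sigma$ be an equivariant automorphism of the sheaf $R$ on $G\times\gf$. Suppose that it is semilinear over $\F[\zf]$ through an element $w\in W$ that preserves $\zf$. Then it is semilinear over $\F[Z]$ through $w$. If $w$ is trivial on $\zf$, then $\sigma$ is multiplication by a unit of $\F[Z]$.
\end{lemma}

\begin{proof}
On $\Uc$ the $Z$-coordinate is determined by $\Phi$, $x$ and the $\zf$-coordinate. This gives the first claim. In the second, $\sigma$ is an invariant unit on $\Uc$. It therefore has the form $uP/P'$, with $u\in\F[Z]^\times$ and $P,P'$ coprime products of linear forms on $\zf$. Then $PR=P'R$. By flatness, $P$ is a nonzerodivisor on $R/P'R$, so this quotient is zero and $P'$ is constant. By symmetry, so is $P$.
\end{proof}

Put $\Qc=\Yb(I,\mu)=R\otimes^L_{\F[Z\times\zf]}\F$. It is connective. It lies in degrees $\ge-r$, since it equals $\overline{\Zc}(I,\mu)\otimes^L_{\F[Z]}\F$.

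\begin{lemma}\label{lem:rankone}
Suppose that $S\setminus I=\{\alpha\}$. Then Theorem~\ref{thm:induction}(1) holds. Moreover $R$ has an involution $\sigma_\alpha$, semilinear through inversion on $Z\times\zf$, which acts by $1$ on $H^0\Qc=\Yb(S,\mu)$ and by $-1$ on $H^{-1}\Qc=\Yb(S,\mu^+)$.
\end{lemma}

\begin{proof}
Consider the triangle $\Yc(S,\mu^+)[1]\to\Yc(I,\mu)\to\Yc(S,\mu)$. Its first two terms are connective, hence so is the third. The same holds for $-\Lambda$, so Lemma~\ref{lem:CM} gives (1).

Write $\Zc=\Zc(I,\mu)$, and let $t$ be the coordinate $\alpha$ on $Z\cong\Gm$. The triangle shows that $t-1$ has cokernel $\Yc(S,\mu)$ and kernel $\Yc(S,\mu^+)$ on $\Zc$. The cokernel is torsion-free on $X$, so it is the image of $\Zc$ in its sections over $X^{\reg}$. As $\Zc$ is Cohen--Macaulay, the kernel is the module of sections of $\Zc$ supported on $X$. This module also embeds in the sections over $X^{\reg}$.

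By Proposition~\ref{prop:positive}(2), Lemma~\ref{lem:trace}(2) and Lemma~\ref{lem:levi}, there is an automorphism $\sigma$ of $H^0\Tc(I,\mu)$ that is semilinear through $-1$ on $\zf$. By Lemma~\ref{lem:formal}(3) it induces compatible automorphisms of $R$ and $\Zc$. On the line bundle $\Zc|_{X^{\reg}}$ it is a scalar, which we rescale to $1$. It then acts trivially on both the kernel and the cokernel of $t-1$ on $\Zc$. By flatness, the same is true on $\overline{\Zc}$.

By Lemma~\ref{lem:units}, $\sigma$ inverts $Z$. It therefore acts by $-1$ on the ideal $(t-1)$ modulo its square, which gives the sign on $H^{-1}\Qc$. Finally, $\sigma^2$ is a unit of $\F[Z]$ that is invariant under inversion. So it is a constant, and its action on $H^0\Qc$ shows that it is $1$.
\end{proof}

For general $r$ and $\alpha\in K$, apply Lemma~\ref{lem:rankone} to $L^{\{\alpha\}}$ and induce. This gives an involution $\sigma_\alpha$ of $R_K$ that acts trivially on the nonzero quotient $H^0\Yb_{L^K}(I\cup K,\mu)$. It covers an element of $W$ that preserves $\zf$ and acts on the real form of $\zf$ as the reflection in $\ker\alpha$.

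These reflections preserve the arrangement of restricted roots, and they are the reflections in the walls of one chamber. So they are the Coxeter generators of a finite group $\Gamma$, whose order divides $|W|$. Let $\Gamma_K$ be the subgroup generated by the reflections with $\alpha\in K$.

The $\sigma_\alpha$ satisfy the Coxeter relations. To check the relation $(\sigma_\alpha\sigma_{\alpha'})^n=1$ we may assume that $S\setminus I=\{\alpha,\alpha'\}$. By Lemma~\ref{lem:units}, the left side is a unit of $\F[Z]$. It commutes with $\sigma_\alpha\sigma_{\alpha'}$, which fixes no nontrivial character of $Z$. So it is a constant, and its action on $H^0\Yb(S,\mu)$ shows that it is $1$.

Thus each $R_K$ is a module over $\F[Z\times\zf]\rtimes\Gamma_K$, compatibly with induction. In particular $\Gamma$ acts on $\Qc$, which splits into isotypic components.

\begin{proposition}\label{prop:split}
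Theorem~\ref{thm:induction}(1) holds. The map $\Qc\to\Yb(S,\mu)$ identifies its target with the coinvariants $\Qc_\Gamma$, and the sign component $\Qc_{\sgn}$ is isomorphic to $\Yb(S,\mu^+)[r]$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rankone} we may assume that $r\ge2$. Consider the $\infty$-category of pairs $(K,\mathcal{G})$, where $K\subset S\setminus I$ and $\mathcal{G}$ is an object of $D(L^K)$ over $\F$. A map $(K,\mathcal{G})\to(K',\mathcal{G}')$ is an inclusion $K\subset K'$ together with a map $\Ind\mathcal{G}\to\mathcal{G}'$. There are two functors from the poset of subsets $K$ to this category, with values
\[\mathcal{G}_K=\Yb_{L^K}(I\cup K,\mu),\qquad\mathcal{G}'_K=\F\otimes^L_{\F[Z\times\zf]\rtimes\Gamma_K}R_K.\]
The first comes from the closed immersions between the zero loci. The second comes from the bar construction, applied to the sheaves $R_K$.

Restrict to proper subsets $K$. By induction, $\mathcal{G}_K\cong\mathcal{G}'_K$ is a sheaf. Its induction to any $L^{K'}$ is a summand of $\Yb_{L^{K'}}(I,\mu)$, and so is connective. The space of maps from a connective object to a sheaf is discrete. Hence all these objects lie in a full subcategory that is an ordinary category. The isomorphisms $\mathcal{G}_K\cong\mathcal{G}'_K$ commute with the transition maps, since on $H^0$ everything is a quotient of the $R_K$. So the two functors are equivalent on proper subsets.

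Induce to $G$, and let $\Pc$ be the colimit over proper subsets $K$. For the first functor, Lemma~\ref{lem:formal}(1) gives a triangle
\[\Yb(S,\mu^+)[2r-1]\to\Pc\to\Yb(S,\mu).\]
For the second, $\Ind\mathcal{G}'_K=\Qc_{\Gamma_K}$. The homotopy colimit of the sets $\Gamma/\Gamma_K$ is the Coxeter complex, a sphere of dimension $r-1$. As $l\nmid|\Gamma|$, we obtain
\[\Pc\cong\Qc_\Gamma\oplus\Qc_{\sgn}[r-1].\]

In particular $\Pc$ is connective. By Proposition~\ref{prop:newton} and the triangle, so is $\Yc(S,\mu)$. The same holds for $-\Lambda$, and Lemma~\ref{lem:CM} gives Theorem~\ref{thm:induction}(1).

It follows that $\Pc$ has cohomology only in degrees $0$ and $1-2r$. But $\Qc_\Gamma$ lies in degrees $\ge-r>1-2r$, and $\Qc_{\sgn}[r-1]$ lies in negative degrees. Hence $\Qc_\Gamma=\Yb(S,\mu)$ and $\Qc_{\sgn}[r-1]=\Yb(S,\mu^+)[2r-1]$.
\end{proof}

This completes the proof of Theorem~\ref{thm:induction}.

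\subsection{Proof of Theorem~\ref{thm:res}}

Take $\Lambda$ to be the root lattice. Then $I=\emptyset$, $\mu=0$ and $\Gamma=W$. By Theorem~\ref{thm:induction}, $Rf_*\Oc_Y$ is a flat Cohen--Macaulay sheaf with dual $Rf_*\Oc_Y(\alpha_S)$. Its generic fibre is $\Oc_{X_E}$. It remains to show that it is generated by $1$, and we may check this modulo $\varpi$.

Now $R$ is a ring. Over the locus where $x$ is regular semisimple, $\Uc\to\overline{\Cc}_G$ is an \'etale $W$-cover. The involution $\sigma_\alpha$ is $\phi s_\alpha$, where $s_\alpha$ is the deck transformation and $\phi=\sigma_\alpha(1)$. Write $\phi=uP/P'$ as in Lemma~\ref{lem:units}. Since $\phi\in R$, flatness shows that $P'$ is constant. Since $\phi\,s_\alpha(\phi)=1$, so is $P$. Thus $\phi\in\F[T]^\times$. It takes the value $1$ at the identity, because $\sigma_\alpha$ is trivial on $\Yb(S,0)$.

So the deck transformations preserve $R$, and they agree with the $\sigma_\alpha$ on $R/\mf R$, where $\mf$ is the ideal of $(1,0)\in T\times\tf$. By Proposition~\ref{prop:split},
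\begin{equation}\label{eq:quotient}
\Yb(S,0)=(R/\mf R)_W=R^W/(\mf R)^W.
\end{equation}

The derived schemes defining $\overline{\Tc}(\emptyset,0)$ and $\overline{\Cc}_G$ are the fixed loci of $\Phi$ on the smooth varieties $\gt$ and $\gf$. Their dualizing line bundles are therefore trivial, compatibly with \'etale maps. Grothendieck duality for the proper map between them gives a trace $R\to H^0(\Oc_{\overline{\Cc}_G})$. Over the regular semisimple locus this is the trace of the $W$-cover. As $R$ embeds in $\Oc(\Uc)$, the composite back to $R$ is $\sum_{w\in W}w$. Hence the functions on $G\times\gf$ surject onto $R^W$, and so onto \eqref{eq:quotient}. \qed

\section{The special fibre}\label{sec:fibre}

By \eqref{eq:product}, it suffices to prove Theorem~\ref{thm:fibre} for $\overline{X}$ with $G$ simple and adjoint. This scheme is Cohen--Macaulay of dimension $\dim G$.

\subsection{Components and normality}

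Theorem~\ref{thm:res} shows that $Y\to X$ is surjective. So $\overline{X}$ consists of the commuting pairs $(\Phi,x)$ that are conjugate into $U\times\nf$. Every commuting pair of a unipotent $\Phi=\exp y$ and a nilpotent $x$ has this form. Indeed, the group $\{\exp ty\}$ centralizes $x$, and so it has a fixed point on the Springer fibre of $x$. Thus $\overline{X}_{\mathrm{red}}$ is the nilpotent commuting variety. By Premet \cite{Pre}, its components correspond to the distinguished orbits. This proves (1).

By the classification of nilpotent orbits, the regular orbit is the only distinguished one exactly in types $A_n$, $B_2$ and $B_3$. In these cases the smooth open set $\overline{X}{}^{\reg}$ is dense, so $\overline{X}$ is reduced. As $X_E$ is smooth, Serre's criterion shows that $X$ is normal. This proves (2).

For (3), types $A_1$ and $A_2$ are covered by \cite{FS}. If $\overline{X}$ is reducible then it is not normal, since all its components contain $(1,0)$. In the remaining cases $\overline{X}$ is the conormal variety of the nilpotent cone, because the centralizer of $x$ is $[\gf,x]^\perp$. At a subregular point the nilpotent cone is smoothly equivalent to the surface $bc=a^k$. Here $k=n+1$ in type $A_n$, and $k=2n$ in type $B_n$ \cite[\S6.4]{Slo}. So $k\ge4$ in our cases.

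Away from the zero section, the conormal variety of this surface is a $\Gm$-bundle over the blow-up of the ideal $(b,c,a^{k-1})$. On the chart where $b'=b/c$ is invertible, put $a'=a^{k-1}/c$. Then $c=aa'/b'$, and the chart is the surface
\[a'^2=b'a^{k-2}.\]
It is singular along the divisor $a=a'=0$. This proves (3).

\subsection{Type $C_6$}

We work in $Sp_{12}$, and use the Cayley transform to replace $\Phi$ by an element $y\in\mathfrak{sp}_{12}$. Near $\overline{X}$, the scheme underlying $\overline{\Cc}_G$ becomes the scheme of commuting pairs $(x,y)$. Let $C$ be the open part where $\F^{12}$ is a cyclic $\F[x,y]$-module. On $C$, the centralizer of $(x,y)$ in $\mathfrak{sp}_{12}$ consists of the odd polynomials in $x$ and $y$, and it has dimension $6$. So the tangent spaces of $C$ have dimension $\dim G+6$. This is the dimension of the support of $R$. Hence, near $\overline{X}$, the scheme $C$ is smooth and equal to that support.

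\begin{lemma}\label{lem:traces}
Near $\overline{X}\cap C$, the ideal of $\overline{X}$ is contained in the ideal generated by the traces $\tr(x^iy^j)$ with $i+j>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:quotient}, the ideal of $\overline{X}$ is spanned by sums $\sum_ww(\ell\phi)$, where $\phi\in R$ and $\ell$ is the first eigenvalue of $x$ or of $y$. On $\Uc$, let $H$ be the element of the Cartan subalgebra centralizing $(x,y)$ that is dual to the first eigenvalue under the trace form. Our sum is then $\tr(xz)$ or $\tr(yz)$, where $z=\sum_ww(\phi H)$ is a rational section of the centralizer bundle on $C$. It suffices to show that $z$ is regular, and we may check this in codimension one.

The section $z$ is regular where the semisimple parts of $x$ and $y$ are jointly centralized by a torus only. The locus where their centralizer has semisimple rank $d$ has codimension at least $d$. So only $d=1$ remains. There the cover is locally a union of double covers, each obtained by adjoining an eigenvalue $u$ of a nonvanishing $\mathfrak{sl}_2$-component $\xi$ of $x$ or $y$. The only terms of $z$ that could have a pole are multiples of $(\psi-s\psi)\xi/u$, where $\psi\in R$ and $s$ is the involution of the double cover. But $\psi-s\psi$ is divisible by $u$.
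\end{proof}

Consider the algebras $\mathcal{A}=\F[[x,y]]/(g_1,g_2)$, where $g_1$ is odd of order $3$, $g_2$ is even of order $4$, and their leading forms are coprime. Such an algebra has Hilbert function $(1,2,3,3,2,1)$, so its length is $12$ and its socle is odd. An odd functional $\lambda$ that is nonzero on the socle defines a symplectic form $(v,v')\mapsto\lambda(v(-x,-y)v'(x,y))$. Multiplication by $x$ and $y$ is skew for this form, so we obtain a point of $\overline{X}\cap C$.

The ideals $(g_1,g_2)$ depend on six parameters: three for the leading form of $g_1$, two for that of $g_2$, and one for the quintic part of $g_1$. Each ideal gives an orbit of dimension $\dim G-6$. So these points form a subset of $\overline{X}$ of dimension $\dim G$.

A tangent vector to $C$ at such a point deforms $\mathcal{A}$ to
\[\mathcal{A}_\epsilon=\F[\epsilon][[x,y]]/(g_1+\epsilon g_1',\,g_2+\epsilon g_2'),\]
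where $\epsilon^2=0$, $g_1'$ is odd and $g_2'$ is even. Impose the four linear conditions
\[g_2'(0)=0,\qquad\tr(x^2)=\tr(xy)=\tr(y^2)=0.\]
Give $x$ and $y$ order $1$, and give $\epsilon$ order $2$. The two relations still have orders $3$ and $4$, and the associated graded ring of $\mathcal{A}_\epsilon$ is free over $\F[\epsilon]$. In a basis adapted to this filtration, the diagonal entries of a monomial of degree $\ge4$ have order $\ge4$ in $\F[\epsilon]$, and so vanish. Monomials of odd degree are skew, and so have trace zero. By Lemma~\ref{lem:traces}, our vector is tangent to $\overline{X}$.

Thus the tangent spaces of $\overline{X}$ have dimension at least $\dim G+2$ along a subset of dimension $\dim G=\dim\overline{X}$. So $\overline{X}$ is not reduced. This proves Theorem~\ref{thm:fibre}(4). \qed

\end{document}
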